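\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\la}{\lambda}
\newcommand{\io}{\iota}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\sle}{{\rm SLE}}
\newcommand{\hc}[1]{\boxminus #1}
\newcommand{\dip}{\mathsf d}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
 \newtheorem{thm}{Theorem}[section]
 \newtheorem{lem}[thm]{Lemma}
 \newtheorem{corol}[thm]{Corollary}

\title{A Second Nearcritical Window for Planar Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that planar percolation has nearcritical scaling limits which cannot be reached by changing the density. We allow one-way connections and perturb critical bond percolation on $\Z^2$ by an arbitrary weak local rule. The crossing probabilities at scale $n$ converge, and the limit depends on the rule only through a number, which is felt at strength $n^{-3/4}$, and a vector, which is felt at strength $n^{-9/16}$. For generic rules this gives the value $4/3$ for the crossover exponent between isotropic and directed percolation. Limits with different parameters are mutually singular. We also obtain new bounds for the resistor-diode network and the randomly oriented square lattice.
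\end{abstract}

\section{Introduction}
The known nearcritical scaling limits of planar percolation arise from a single operation: on scale $n$, the density is shifted by about $n^{-3/4}$. Nolin and Werner \cite{nw} proved that this makes the exploration path singular with respect to $\sle_6$, and Aumann \cite{au} proved that different shifts give mutually singular paths. Garban, Pete and Schramm \cite{gps18} constructed the limits of the crossing events, and Yao \cite{yao} those of the interfaces. One would like to know whether this family is all that a weak local perturbation of the critical model can produce.

Physicists have long had a candidate for something else. In the resistor-diode network of Redner \cite{red} an edge may conduct in one direction only, and a small preference $\ep$ for one direction is believed to drive the model towards directed percolation. The crossover exponent $\phi$ is defined by saying that the bias $\ep$ becomes visible on the same scale as a density shift $\ep^\phi$. It has been studied by field theory and by simulation \cite{fts,js,zyzd}. Janssen and Stenull \cite{js} estimated $\phi=1.29\pm0.05$ in the plane. For a related model, Fr\"ojdh and den Nijs \cite{fdn} identified the perturbation with the gradient of the energy density, which would be irrelevant in the plane. The randomly oriented lattice of Grimmett \cite{gri} is a special case of Redner's model. We know of no rigorous result on $\phi$ beyond the bound $\phi\ge1$ which follows from monotonicity.

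In this article we determine the limiting crossing probabilities for all local perturbations, directed or not, of strength at most $n^{-b}$ with $b>1/2$ (Theorem~\ref{mainthm}). They form a family with three real parameters. One is the usual nearcritical parameter. The other two form a vector with scaling exponent $9/16$. For a generic bias this gives $\phi=4/3$ (Corollary~\ref{cor:length}), and the new limits are singular with respect to the old ones (Corollary~\ref{cor:sing}). The bound $\phi\ge4/3$ holds for every bias and has consequences for the models of Redner and Grimmett (Corollary~\ref{cor:diode}).

Equality requires that a linear functional of the bias does not vanish. We prove this for an explicit rule, and hence for generic rules of large enough range. We do not prove it for the nearest neighbour rule. Nor do we prove anything about the behaviour far beyond the crossover scale.

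The exponent $2-9/16=23/16$ is known in conformal field theory as the dimension of an antisymmetric two-cluster operator of spin one. It was predicted by Couvreur, Jacobsen and Vasseur \cite{cjv} and studied numerically in \cite{tcdj}. We have not found it linked to the diode problem. Our proof uses the relation between radial SLE and Dyson's Brownian motion due to Cardy \cite{car}, see also \cite{hl}. It borrows the exploration of interfaces across annuli from \cite{gps13} and the idea of nested annuli from \cite{gps10}. Conformal invariance on $\Z^2$ is taken from the recent preprint \cite{oai}.

Section~\ref{sec:not} contains the model and the main theorem. Section~\ref{sec:heu} explains informally where $9/16$ comes from. The proof occupies Section~\ref{sec:proof}, and Section~\ref{sec:diode} treats the nearest neighbour models.

\section{Notation and Statement of the Main Theorem}\label{sec:not}
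We regard $\Z^2$ as a subset of $\C$ and put $B_r=[-r,r]^2$. Each edge carries two opposite \emph{arrows}. Under $P$, the arrows are open independently with probability $1/2$. We write $A\to A'$ if a directed path of open arrows leads from $A$ to $A'$.

In any directed graph, let $f$ be the indicator of $A\to A'$, as a function of the state of two opposite arrows. Then
\begin{equation}\label{eq:rel}
 f(\emptyset)+f(\leftrightarrow)=f(\to)+f(\leftarrow).
\end{equation}
Indeed, a self-avoiding path uses at most one of the two arrows, and from one path through each of them we can build a path through neither. So for independent edges the probability of $A\to A'$ depends only on the marginal laws of the arrows, as observed in \cite{mcd}. Under $P$ it is the connection probability of critical bond percolation.

Fix an integer $R\ge0$. The edges $\{z,z+1\}$ and $\{z,z+i\}$ with $z\in B_R\cap\Z^2$ form a \emph{cell}, whose translates by $(2R+1)\Z^2$ partition the edges. A \emph{rule} is a real function $g$ of the arrows in the cell with $E[g]=0$. Let $\G_R$ be the space of rules, with the supremum norm. A rule is \emph{even} if reversing all arrows preserves it, and \emph{odd} if this changes its sign. For $\|g\|\le1$, let $P^g$ be the law under which the cells are independent, each with density $1+g$ with respect to $P$.

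A \emph{test region} $Q=(D,A,A')$ consists of a compact connected set $D$, bounded by finitely many disjoint simple polygons with horizontal and vertical sides, and two disjoint unions of sides $A$ and $A'$. Let $\hc{nQ}$ be the event that $nA\to nA'$ inside $nD$. Here the corners are moved to lattice points, in any way, by a bounded distance.

For $\theta_1<\theta_2<\theta_3<\theta_4<\theta_1+2\pi$ we put
$$ h(\theta)=\prod_{j<k}\Big(\sin\frac{\theta_k-\theta_j}2\Big)^{1/3},\qquad \bar\theta=\tfrac14(\theta_1+\theta_2+\theta_3+\theta_4). $$
If $D$ is a rectangle and $z$ an interior point, let $\rho_z$ be the conformal radius of $D$ at $z$. Let $\theta^z$ be the angles of the corners after mapping $D$ conformally to the unit disc with $z\mapsto0$.

\begin{thm}\label{mainthm}
There are positive functions $a_+$ and $a_-$, regularly varying with indices $-5/4$ and $-23/16$, linear maps $\Lambda:\G_R\to\R$ and $V:\G_R\to\C$ for every $R$, and functions $F_Q:\R\times\C\to[0,1]$ not depending on $R$, with the following properties.
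\begin{enumerate}
\item[(i)] Let $b>1/2$. Suppose that along some sequence $n\to\infty$ the rules $g_n\in\G_R$ satisfy
$$ \|g_n\|\le n^{-b},\qquad n^2a_+(n)\Lambda(g_n)\to\la,\qquad n^2a_-(n)V(g_n)\to v . $$
Then $P^{g_n}[\hc{nQ}]\to F_Q(\la,v)$ for every test region $Q$.
\item[(ii)] $F_Q$ is an everywhere convergent power series in $\la$, $\RE v$, $\IM v$, and
$$ F_{\sigma Q}(\la,v)=F_Q(\sigma^{3/4}\la,\sigma^{9/16}v),\qquad\sigma>0. $$
For a rectangle crossed from left to right,
$$ F_Q(\la,v)=F_Q(0,0)+\la\int_D\frac{h(\theta^z)}{\rho_z^{5/4}}\,d^2z+\RE v\int_D\frac{h(\theta^z)}{\rho_z^{23/16}}\,d^2z+O(\la^2+|v|^2). $$
For a crossing from bottom to top, $\RE v$ is replaced by $\IM v$.
\item[(iii)] $\Lambda$ vanishes on odd rules and $V$ on even rules. For all large $R$, the map $(\Lambda,V):\G_R\to\R\times\C$ is onto.
\end{enumerate}
\end{thm}

Thus, for large $R$, we have $V(g)\ne0$ for all odd rules outside a subspace of codimension two. Here is an explicit one. Consider the configuration in $B_R$ in which the left and right sides are open in both directions, the segment between their midpoints is open towards the right, and all other arrows are closed. Let $g$ be its indicator minus the indicator of its reversal. The proof shows that $V(g)\ne0$ for all large $R$.

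For an odd rule $g$ and $\delta>0$, define the \emph{crossover length} $n_g(\ep)$ as follows. It is the least integer $n$ for which the probability of crossing $[0,n]^2$ to the right, or that of crossing it upwards, differs by more than $\delta$ between $P^{\ep g}$ and $P$.

\begin{corol}\label{cor:length}
Let $\delta$ be small and $g$ odd. Then $n_g(\ep)\ge\ep^{-16/9+o(1)}$ as $\ep\downarrow0$. If $V(g)\ne0$, then $n_g(\ep)=\ep^{-16/9+o(1)}$.
\end{corol}
\begin{proof}
Let $\gamma>0$, $\ep\to0$ and $n\le\ep^{-16/9+\gamma}$. The differences tend to zero, trivially for bounded $n$, and by (i) with $\la=v=0$ for $n\to\infty$. If $V(g)\ne0$, choose $n$ so that $\ep n^2a_-(n)|V(g)|$ tends to a small positive constant. Then $n=\ep^{-16/9+o(1)}$, and by (i) and (ii) one of the differences stays bounded away from zero.
\end{proof}

The characteristic length of a density shift $s$ is $s^{-4/3+o(1)}$. It equals $\ep^{-16/9+o(1)}$ for $s=\ep^{4/3}$, so $\phi=4/3$.

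\begin{corol}\label{cor:sing}
In the situation of (i), consider limit points of the joint law of the events $\hc{nQ}$, where $Q$ runs through the dyadic squares in $[0,1]^2$, crossed to the right or upwards. Limit points with different $(\la,v)$ are mutually singular.
\end{corol}
\begin{proof}
We use a counting argument, as in the undirected case \cite{au2}. For $\sigma=2^{-j}$ take $\sigma^{-2}/4$ disjoint closed squares of side $\sigma$. Their crossings are independent, so the fraction of crossed squares has variance $O(\sigma^2)$. By (ii), for one of the two directions, its means under the two laws differ by at least $c\sigma^{3/4}$. By Chebyshev's inequality this fraction identifies the law with error probability $O(\sigma^{1/2})$. These errors are summable, and the Borel--Cantelli lemma applies.
\end{proof}

\section{Heuristics}\label{sec:heu}
This section is informal and is not used later.

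Raise the probability of the arrow from $z$ to $z+1$ by $\ep$ and lower that of the opposite arrow by $\ep$. This affects a crossing only if the edge is pivotal. It helps if $z$ is attached to the source and $z+1$ to the target, and it harms in the opposite case. The two cases differ by half a turn of the four arms. So the first order effect is $\ep\,n^{-5/4}E[\cos W]$, where $W$ is the winding of the arms between the edge and scale $n$.

According to Wieland and Wilson \cite{ww}, the winding of four $\sle_6$ curves is nearly Gaussian with variance $\frac6{16}\log n$. Hence $E[\cos W]\approx n^{-3/16}$. Summing over $n^2$ edges gives $\ep\,n^{2-5/4-3/16}=\ep\,n^{9/16}$.

There are three obstacles to a proof. First, $E[\cos W]$ is polynomially small, so a central limit theorem does not determine it. We need the top of the spectrum of the operator which carries a signed perturbation from one scale to the next. Second, the slowly decaying mode might be invisible to connection events. Third, $\ep=n^{-9/16}$ lies far outside the usual window, so monotone comparison gives nothing. We therefore expand to all orders in $\ep$ and use the cancellation at every perturbed cell simultaneously. Two cells at distance $u$ then have weight $u^{-2\cdot23/16+5/4}=u^{-13/8}$, which is locally integrable in the plane.

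\section{Proof of the Main Theorem}\label{sec:proof}
Section~\ref{ssec:ring} computes the two leading terms of a labelled four arm probability. Section~\ref{ssec:one} deduces the effect of one perturbed cell, and Section~\ref{ssec:many} bounds the joint effect of many. Section~\ref{ssec:limit} passes to the limit. Throughout,
$$ x_+=\tfrac54,\qquad x_-=\tfrac{23}{16},\qquad y=\tfrac{25}{16}. $$
By \eqref{eq:rel} we treat all unperturbed edges as undirected critical bond percolation. We use the following facts about that model.
\begin{enumerate}
\item[(F1)] The interface in a Jordan domain with two marked points converges to $\sle_6$, and the collection of all loops converges to ${\rm CLE}_6$ \cite{oai}. This has the usual consequences, whose derivations need only RSW estimates. The interface and its driving function also converge when simply connected lattice domains converge in the Carath\'eodory sense \cite{ks}. In a finitely connected domain with piecewise analytic boundary, the joint law of the connections between finitely many boundary arcs converges, and for simply connected domains the limit is conformally invariant \cite{cn,ss,gps13}.
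\item[(F2)] Four alternating arms cross $B_s\setminus B_r$ with probability $\pi_4(r,s)=(r/s)^{5/4+o(1)}$ as $r/s\to0$. Four alternating arms and a fifth disjoint one have probability $O((r/s)^2)$. In a half plane, the exponents of one, two and three alternating arms are $1/3$, $1$ and $2$. The central edge of $B_s$ is pivotal for a crossing with probability comparable to $\pi_4(1,s)$. See \cite{kes,sw,nol}. The values $5/4$ and $1/3$ rest on (F1).
\item[(F3)] The probability of an open or dual crossing of a lattice quad tends to zero, uniformly, as its extremal length tends to infinity \cite{ks,dmt}.
\end{enumerate}

\subsection{A Ring Crossing Lemma}\label{ssec:ring}
An \emph{outer quad} $\Om$ is a simply connected lattice domain containing $0$ whose boundary is divided by four corners into alternately open and dual arcs. One open arc is called the source and the other the target. Let $\varphi$ map $\Om$ conformally onto the unit disc with $\varphi(0)=0$ and $\varphi'(0)=1/\rho>0$. The corners go to points $e^{i\theta_j}$, numbered so that $[\theta_1,\theta_2]$ is the source. The vector $\theta$ is defined modulo $2\pi(1,1,1,1)$.

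An \emph{inner quad} $\io$ is a compact set containing $0$ whose complement in the sphere is simply connected and marked in the same way. Let $\Phi(z)=z+O(1)$ map this complement onto $\{|z|>\kappa\}$, with the corners going to $\kappa e^{i\theta'_j}$. We define
\begin{align*}
 \Psi_+(\Om)&=\rho^{-x_+}h(\theta),& \Psi_-(\Om)&=\rho^{-x_-}h(\theta)\,ie^{i\bar\theta},\\
 \Psi_+(\io)&=\kappa^{x_+}h(\theta'),& \Psi_-(\io)&=\kappa^{x_-}h(\theta')\,ie^{i\bar\theta'}.
\end{align*}
Exchanging source and target adds $\pi$ to $\bar\theta$, so it changes the sign of $\Psi_-$. Under rotations and reflections $\Psi_-$ transforms as a vector. For a centred square with source on the left we have $\bar\theta=3\pi/2$, so $\Psi_->0$.

For $\io\subset\Om$, let $K(\Om,\io)$ be the probability that each of the four arcs of $\io$ is joined to the corresponding arc of $\Om$ by a path of its own type in the \emph{ring} $\Om\setminus\io$. Put $K_\pm(\Om,\io)=K(\Om,\io)\pm K(\Om,\io^*)$, where $\io^*$ is $\io$ with source and target exchanged.

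\begin{lem}\label{lem:ring}
There are real constants $c_\pm$ such that, uniformly over all quads with $\kappa/\rho$ small,
$$ K_\pm(\Om,\io)=c_\pm\RE\big(\Psi_\pm(\io)\overline{\Psi_\pm(\Om)}\big)+O\big((\kappa/\rho)^y\big)+o(1), $$
where $o(1)\to0$ as $\kappa\to\infty$.
\end{lem}

We prepare the proof by four lemmas. Every ring is conformally equivalent to an annulus $\{e^{-t}<|z|<1\}$. We call $t$ and the angles of the eight corners its \emph{parameters}. The angles are defined up to a common rotation.

\begin{lem}\label{lem:conv}
There is a continuous function $k_t(\theta,\theta')$, vanishing when two corners coincide, such that $K(\Om,\io)$ differs by $o(1)$ from the value of $k$ at the parameters of the ring. This holds as $\kappa\to\infty$, uniformly over all rings with $t\ge1$.
\end{lem}
\begin{proof}
By (F2) and (F3), $K$ is small if $t$ is large or two corners are close. So we may consider a sequence of rings $U$ whose parameters converge to a non-degenerate limit. We measure distances in the round annulus. Let $U^\delta\subset U$ correspond to $\{e^{-t+\delta}<|z|<e^{-\delta}\}$, with the same corner angles.

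We first compare $U$ with $U^\delta$. Fix a small $\eta$ and cover $\partial U^\delta$ by arcs $J$ of length $\eta$. For each $J$, consider the open crossings to $J$ of the half disc of radius $2\eta$ in $U^\delta$ around its midpoint. Reveal a maximal family of disjoint crossings from left to right. Their number is tight by RSW and the BK inequality. Given one of them, the configuration to its right and in $U\setminus U^\delta$ is unbiased. Apply (F3) to dual crossings between the distances $2\delta$ and $\eta$ from its end point. It follows that the crossing is joined to $\partial U$ within distance $\eta$ of that point, with probability tending to one as $\delta\to0$. Every crossing meets one of the family, and the same argument applies to dual crossings.

Hence, with high probability, every long open or dual path ending on $\partial U^\delta$ is joined to $\partial U$ within distance $O(\eta)$. By (F3), it is also unlikely that a long path comes within $O(\eta)$ of a corner. On the good event each of the four connections holds in $U$ if and only if it holds in $U^\delta$, since a connecting path extends, and so do the paths of the other type which prevent a connection. So the two probabilities are close for small $\delta$.

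After rescaling and passing to a subsequence, $U^\delta$ converges to a ring with analytic boundary. Explore the interface from one outer corner until it hits the inner boundary or the event has failed. It converges to a stopped $\sle_6$, whose law is invariant under conformal maps of the ring \cite{dub,zhan}. What remains is a connection event in a simply connected domain. Its probability has a conformally invariant limit by (F1) and the preceding comparison. Thus $K$ converges to a function of the limiting parameters. This function is continuous because the sequence was arbitrary.
\end{proof}

Clearly $k$ is invariant under common rotations. The reflection $z\mapsto e^{-t}/\bar z$ gives $k_t(\theta,\theta')=k_t(\theta',\theta)$.

\begin{lem}\label{lem:dist}
If $\delta=\kappa/\rho$ is small, the parameters of $\Om\setminus\io$ are $(\log(1/\delta),\theta,\theta')+O(\delta)$.
\end{lem}
\begin{proof}
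Let $G$ map the ring onto the round annulus. The functions $H=\log(G/\varphi)$ and $H'=\log(G/\Phi)$ are single valued. By Koebe's theorem and the maximum principle, $\RE H$ is bounded on $\{C\delta<|\varphi|<1\}$, and it vanishes on $\partial\Om$. Therefore
$$ H=H_0+\sum_{m\ge1}\big(\alpha_m\varphi^{-m}-\bar\alpha_m\varphi^m\big),\qquad|\alpha_m|\le(C\delta)^m . $$
We rotate $G$ so that $H_0=0$. Then $H=O(\delta)$ on $\partial\Om$. On the circle $|z|=\sqrt{\kappa\rho}$ we have $H=\alpha_1\rho/z+O(\delta)$, so the mean of $H$ over this circle is $O(\delta)$.

In the same way, $H'$ on $\partial\io$ differs by $O(\delta)$ from its mean over the circle. The mean of $H-H'=\log(\Phi/z)-\log(\varphi/z)$ is $\log\rho$. Hence $G=(1+O(\delta))\Phi/\rho$ on $\partial\io$.
\end{proof}

\begin{lem}\label{lem:hoelder}
If the parameters are changed by $O(e^{-t})$, then $k$ changes by $O(e^{-yt})$.
\end{lem}
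\begin{proof}
We argue in lattice approximations of the round annulus. Moving an outer corner by $O(e^{-t})$ affects the event only if there is an arm from the swept arc to distance $1/2$, and four alternating arms cross $\{e^{-t}<|z|<1/2\}$. These events are independent. By (F2) the probability is at most $e^{-(1/3+5/4+o(1))t}$, and $1/3+5/4>y$. The same bound holds for $k$ itself if two corners are within $O(e^{-t})$. Inner corners follow by symmetry.

To lower $t$, remove from the annulus a disc of radius $u$ around the midpoint of the longest outer arc. This lowers $\log\rho$ by an amount comparable to $u^2$ and moves $\theta$ by $O(u^2)$. By Lemma~\ref{lem:dist} and continuity, some $u=O(e^{-t/2})$ gives exactly the desired modulus, and moves all angles by $O(e^{-t})$. A half circuit of either type around the removed disc makes the removal irrelevant. So the event changes only if two arms of different type go from this disc to distance $1/2$. Together with the four arms this has probability at most $e^{-(1/2+5/4+o(1))t}$.
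\end{proof}

Grow a radial $\sle_6$ from the $j$-th corner of an outer quad, parametrised by $-\log\rho$. Until two corners collide, $\theta$ is a diffusion with generator
$$ \mathcal L_j=3\partial_j^2-\sum_{k\ne j}q_{jk}\partial_k,\qquad q_{jk}=\cot\frac{\theta_j-\theta_k}2 . $$
We have $\partial_j\log h=\frac16\sum_kq_{jk}$ and $(q_{jk}-q_{jl})q_{kl}=1+q_{jk}q_{jl}$. With sums over indices different from $j$, this gives
\begin{align*}
 3\,\partial_j^2h/h&=-\tfrac34-\tfrac16\sum_kq_{jk}^2+\tfrac16\sum_{k<l}q_{jk}q_{jl},\\
 -\sum_kq_{jk}\,\partial_kh/h&=\tfrac16\sum_kq_{jk}^2-\tfrac16\sum_{k<l}(1+q_{jk}q_{jl}).
\end{align*}
Hence $\mathcal L_jh=-\frac54h$, and
\begin{equation}\label{eq:doob}
 h^{-1}\mathcal L_j(hf)=-\tfrac54f+3\partial_j^2f+\sum_{k\ne j}q_{jk}(\partial_j-\partial_k)f .
\end{equation}
In particular $\mathcal L_j(he^{i\bar\theta})=-\frac{23}{16}he^{i\bar\theta}$. So $\Psi_+$ and $\Psi_-$ of the unexplored quad are martingales on bounded time intervals, if we set them to zero from the first collision on.

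Let $\mathcal P_s$ be the semigroup of $\frac14\sum_j\mathcal L_j$, killed at the first collision.

\begin{lem}\label{lem:dyson}
There are projections $\Pi_+$ onto the multiples of $h$ and $\Pi_-$ onto the span of $h\cos\bar\theta$ and $h\sin\bar\theta$, bounded in the supremum norm and commuting with $\mathcal P_s$, such that for $s\ge1$
$$ \big\|\mathcal P_sf-e^{-x_+s}\Pi_+f-e^{-x_-s}\Pi_-f\big\|_\infty\le Ce^{-2s}\|f\|_\infty . $$
\end{lem}
\begin{proof}
By \eqref{eq:doob}, $\mathcal P_sf=e^{-5s/4}h\,\mathcal Q_s(f/h)$, where $\mathcal Q$ has the generator $\frac34\Delta+\frac12\sum_{j\ne k}q_{jk}\partial_j$. This is Dyson's circular Brownian motion with $\beta=4/3$. It has no collisions and is reversible for the probability measure $\mu\propto h^4d\theta$ \cite{cl}.

The centre $\bar\theta$ is a Brownian motion of variance $3s/8$, independent of the differences of the angles. Its Fourier modes $e^{im\bar\theta}$ decay at the rates $3m^2/16$. On vectors $u$ with $\sum_ju_j=0$, the derivative of the drift has the quadratic form
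$$ -\tfrac14\sum_{j<k}(1+q_{jk}^2)(u_j-u_k)^2\le-|u|^2 . $$
So two copies of the difference process with the same noise approach each other at rate $1$, and its spectral gap is at least $1$. Consequently $\mathcal Q_s$ has norm at most $e^{-3s/4}$ on the orthogonal complement of $1,\cos\bar\theta,\sin\bar\theta$ in $L^2(\mu)$.

Since the drift is contracting, a bounded extra drift makes two copies meet by time $1$. Girsanov's theorem then gives Wang's inequality $(\mathcal Q_1f)^2(\theta)\le C\mathcal Q_1(f^2)(\tilde\theta)$ for all $\theta,\tilde\theta$ \cite{wang}. Integrating over $\tilde\theta$ shows that $\mathcal Q_1$ is bounded from $L^2(\mu)$ to $L^\infty$. Finally $\|f/h\|_{L^2(\mu)}\le C\|f\|_\infty$. The lemma follows, with $\Pi_\pm f$ equal to $h$ times the corresponding orthogonal projection of $f/h$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ring}]
Fix $\theta'$ and write $k_t=k_t(\cdot,\theta')$. Let $t$ be large and $s\in[1,2]$. In the round annulus of modulus $t+s$, explore the interfaces from the four outer corners in turn, each for time $s/4N$, and do $N$ rounds. They stay away from the inner boundary by Koebe's theorem. By (F1) and the locality of $\sle_6$, the pieces are radial $\sle_6$ curves in the limit. By Lemma~\ref{lem:conv}, the value of $k$ for the unexplored ring is a martingale.

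We stop early if two outer corners come within $\eta\le e^{-t}$. In that case this value is $O(e^{-yt})$, by Lemmas~\ref{lem:dist} and~\ref{lem:hoelder}. Otherwise the same lemmas show that its final value is $k_t(\theta_s)+O(e^{-yt})$, where $\theta_s$ are the final angles. As $N\to\infty$, the stopped angle process converges to the stopped diffusion with the averaged generator, whose coefficients are smooth away from collisions. Letting then $\eta\to0$, we get
$$ k_{t+s}=\mathcal P_sk_t+O(e^{-yt}), $$
uniformly in $\theta,\theta',s$. Apply Lemma~\ref{lem:dyson} and recall that $x_+<x_-<y<2$. It follows that $e^{x_\pm t}\Pi_\pm k_t$ converges with error $O(e^{(x_\pm-y)t})$, and that $k_t-\Pi_+k_t-\Pi_-k_t=O(e^{-yt})$. Thus
$$ k_t(\theta,\theta')=h(\theta)h(\theta')\Big[b_+(\theta')e^{-x_+t}+\RE\big(b_-(\theta')e^{i(\bar\theta-\bar\theta')}\big)e^{-x_-t}\Big]+O(e^{-yt}) $$
for some rotation invariant functions $b_\pm$. The symmetry of $k$ gives $b_\pm(\theta')=\overline{b_\pm(\theta)}$ for all $\theta,\theta'$. So $b_\pm$ are real constants. Put $c_\pm=2b_\pm$ and apply Lemmas~\ref{lem:conv}--\ref{lem:hoelder}.
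\end{proof}

\subsection{One Perturbed Cell}\label{ssec:one}
An \emph{insertion} in $B_r$ is a signed measure of total mass zero on finite directed graphs which replace the configuration in $B_r$ and are attached to the vertices of $\partial B_r$. We identify two insertions if they give the same mass to $A\to A'$ for every exterior directed graph and all sets $A,A'$ of its vertices. Let $X_r$ be the resulting space, and $\|\nu\|$ the infimum of the total variations of the representatives of $\nu$.

Reversal of all arrows splits $X_r$ into an even part $X_r^+$ and an odd part $X_r^-$. For $s\ge r$, let $T_s\nu\in X_s$ be $\nu$ surrounded by percolation in $B_s\setminus B_r$. This preserves parity and does not increase the norm. For an outer quad $\Om\supset B_r$, let $\langle\nu,\Om\rangle$ be the mass of the event that the source reaches the target, with percolation in $\Om\setminus B_r$.

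Between two given vertices, or two connected open arcs, we define the \emph{dipoles}
$$ \dip_+=\delta_\leftrightarrow-\delta_\emptyset,\qquad\dip_-=\delta_\to-\delta_\leftarrow . $$
By \eqref{eq:rel}, every measure of mass zero on the four states is identified with a combination of these. If $\dip_\pm$ is placed between the source and the target of an inner quad $\io$, the crossing of $\Om$ gets the mass $K_\pm(\Om,\io)$.

In the rest of this subsection we fix a sign and write $x,c,\Psi,\dip$ for $x_\pm,c_\pm,\Psi_\pm,\dip_\pm$. Scalars are real for the sign $+$ and complex for the sign $-$.

\begin{lem}\label{lem:step}
There are real linear scalar valued maps $\ell_r$ on $X_r^\pm$, with $|\ell_r(\nu)|\le C|c|\,r^x\|\nu\|$, and a function $\eta(r)\downarrow0$, such that for $\Om\supset B_r$ and $s\ge r$
\begin{align}
 \big|\langle\nu,\Om\rangle-\RE\big(\ell_r(\nu)\overline{\Psi(\Om)}\big)\big|&\le C\big((r/\rho)^y+\eta(r)\big)\|\nu\|,\label{eq:resp}\\
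 \|T_s\nu\|&\le Cs^{-x}|\ell_r(\nu)|+C\big((r/s)^y+\eta(r)\big)\|\nu\|.\label{eq:norm}
\end{align}
If $r\to\infty$ with $s/r$ bounded, then uniformly in $\nu$
\begin{equation}\label{eq:cons}
 \ell_s(T_s\nu)=\ell_r(\nu)+o(r^x)\|\nu\| .
\end{equation}
\end{lem}
\begin{proof}
For $\sigma=2r,4r,\dots$, reveal all interfaces starting on $\partial B_r$ until they return there or reach $\partial B_\sigma$. Stop at the first $\sigma$ at which at most four of them reach $\partial B_\sigma$. By (F2), $P[\sigma>u]\le C(r/u)^2$.

If fewer than four arrive, at most one open cluster crosses the annulus. Then $B_r$ has no influence on the exterior, and the contribution is zero. If four arrive, the unbounded unexplored component is the complement of an inner quad $\io$ with $\kappa\asymp\sigma$, and percolation in it is unbiased. The insertion and the revealed edges induce a dipole $\alpha\dip$ between the open arcs of $\io$, where $\alpha$ is linear in $\nu$ and $|\alpha|\le\|\nu\|$. We put
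$$ \ell_r(\nu)=c\,E[\alpha\Psi(\io)], $$
with $\alpha=0$ in the first case. The product $\alpha\Psi(\io)$ does not depend on the choice of the source. The bound on $\ell_r$ holds since $x<2$.

If $\sigma$ is at most a small multiple of $\rho$, the conditional mass of the crossing is $\alpha K_\pm(\Om,\io)$, and we apply Lemma~\ref{lem:ring}. Since $y<2$, the errors average to the right side of \eqref{eq:resp}. Larger $\sigma$ contribute $O((r/\rho)^2)\|\nu\|$ to both terms on the left. This proves \eqref{eq:resp}.

For \eqref{eq:norm}, explore inwards from $\partial B_s$, until the first $\sigma=s/2,s/4,\ldots\ge r$ at which at most four interfaces arrive. With probability $O((r/s)^2)$ there is no such $\sigma$, and we bound the conditional norm by $\|\nu\|$. A given value of $\sigma$ has probability $O((\sigma/s)^2)$. If four interfaces arrive, they bound an outer quad $\Om$ with $\rho\asymp\sigma$. The conditional insertion then consists of the revealed edges and the dipole $\langle\nu,\Om\rangle\dip$, so its norm is at most $2|\langle\nu,\Om\rangle|$. If fewer arrive, it is zero. Insert \eqref{eq:resp} and sum over $\sigma$.

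Finally, apply \eqref{eq:resp} to both $\nu$ and $T_s\nu$, with $\Om=B_{Nr}$ crossed to the right and upwards. This bounds the difference in \eqref{eq:cons} by $C(N^{x-y}+N^x\eta(r))r^x\|\nu\|$. Let $N\to\infty$ slowly.
\end{proof}

Next we show that the slow modes are visible to connection events.

\begin{lem}\label{lem:nonzero}
The constants $c_+$ and $c_-$ are not zero.
\end{lem}
\begin{proof}
Fix a large $M$ and let $r\to\infty$. Let $\Om$ be $B_{M^3r}$ with source on the left. Explore its four interfaces one after the other until they hit $B_r$. If all four get there, let $\Om'$ be the unexplored quad around $0$ and $Y=\RE\Psi(\Om')$. Otherwise let $Y=0$. The convergence in (F1) is uniform over the quads which can occur here, by Carath\'eodory compactness. So the martingale property of $\Psi$ gives
\begin{equation}\label{eq:mart}
 r^xE[Y]=r^x\Psi(\Om)+o(1)=C_0M^{-3x}+o(1)
\end{equation}
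with a constant $C_0>0$.

We now imitate $Y$ by an insertion $\nu\in X^\pm_{Mr}$. Sample percolation in $B_{Mr}\setminus B_r$. Consider the event that exactly four interfaces cross this annulus and that neighbouring ones touch each other. They then enclose an outer quad $\Om''\supset B_r$. On this event, put the dipole $\RE\Psi(\Om'')\,\dip$ between the open arcs of $\Om''$, in place of its interior. This does not depend on the choice of the source. Give weight zero to all other configurations. Then $r^x\|\nu\|\le M^{-5/4+o(1)}$, where exponents $o(1)$ refer to $M\to\infty$.

Given the configuration in $\Om\setminus B_r$, let $Y'$ be the resulting mass of the crossing of $\Om$. Thus $E[Y']=\langle\nu,\Om\rangle$. Both $Y$ and $Y'$ are $O(r^{-x})$, and both vanish unless the four interfaces of $\Om$ reach $B_r$. Suppose that they do. A further interface across $B_{Mr}\setminus B_r$ yields a fifth arm there, and so do two neighbouring interfaces which do not touch. Without a fifth arm we have $\Om''=\Om'$ and $Y'=Y$. By (F2),
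$$ r^x\big|E[Y]-\langle\nu,\Om\rangle\big|\le CM^{-2}\pi_4(Mr,M^3r)=M^{-72/16+o(1)} . $$
If $c=0$, then $\ell_{Mr}=0$, and \eqref{eq:resp} gives
$$ \limsup_{r\to\infty}r^x|\langle\nu,\Om\rangle|\le M^{-5/4-2y+o(1)}=M^{-70/16+o(1)} . $$
Since $3x\le69/16$, this contradicts \eqref{eq:mart} for large $M$.
\end{proof}

Let $\nu_r^\pm\in X_r^\pm$ consist of the open left and right sides of $B_r$ with the dipole $\dip_\pm$ between them. For complex $z$, let $z\nu_r^-$ mean $\RE z$ times $\nu_r^-$ plus $\IM z$ times its rotation by $\pi/2$. By lattice symmetry, $\ell_s(T_s\nu_r^\pm)$ is real and $\ell_s(T_s(z\nu_r^\pm))=z\,\ell_s(T_s\nu_r^\pm)$. The box $B_r$ is itself an inner quad. Comparing Lemma~\ref{lem:ring} with \eqref{eq:resp}, as in the proof of \eqref{eq:cons}, we find
\begin{equation}\label{eq:plate}
 \ell_r(\nu_r^\pm)=(c'_\pm+o(1))\,r^{x},\qquad c'_\pm\ne0 .
\end{equation}

\begin{lem}\label{lem:split}
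Let $r_0$ be large, $\nu^*=\nu^\pm_{r_0}$ and $L(s)=\ell_s(T_s\nu^*)$. Then $L$ is slowly varying and of constant sign, and $\|T_s\nu^*\|\asymp|L(s)|s^{-x}$. For every $r$ and $\nu\in X^\pm_r$ there is a unique scalar $z=z(\nu)$ with
$$ \|T_s(\nu-z\nu^*)\|=O(s^{-3/2}) . $$
It is real linear in $\nu$, and $z(\nu_r^\pm)\ne0$ for all $r\ge r_0$.
\end{lem}
\begin{proof}
For a given insertion $\nu$, write $\ell(s)=\ell_s(T_s\nu)$ and $N(s)=s^x\|T_s\nu\|$. Recall that $x<3/2<y$. By \eqref{eq:norm} we can fix an integer $M$ such that, with $q=M^{x-3/2}<1$,
$$ N(Ms)\le C|\ell(s)|+\tfrac q2N(s) $$
for all large $s$. Fix $\Gamma>\max(4C/q,3/|c'_\pm|)$, and call $\nu$ \emph{slow} at $s$ if $N(s)<\Gamma|\ell(s)|$.

If $\nu$ is slow at $s$, then $N(Ms)\le\frac34\Gamma|\ell(s)|$. Moreover \eqref{eq:cons} gives $\ell(s')=(1+o(1))\ell(s)$ for $s\le s'\le Ms$. So for $s\ge r_0$, with $r_0$ large, $\nu$ is slow at $Ms$ too. If $\nu$ is not slow at $s$, then $N(Ms)\le qN(s)$.

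By \eqref{eq:plate}, all non-zero scalar multiples of $\nu_r^\pm$ are slow at $r$ if $r\ge r_0$. They are therefore slow at all scales $M^jr$. This proves the first assertion, for $\nu^*$ and equally for $\nu_r^\pm$.

For general $\nu$ and large $j$, let $Z_j$ be the set of $z$ for which $\nu-z\nu^*$ is not slow at $M^jr_0$. These sets are closed and decrease with $j$. They are bounded, since all multiples of $\nu^*$ with $|z|=1$ are slow. They are not empty, since one value of $z$ makes $\ell$ vanish. For $z$ in their intersection, $N$ decreases by the factor $q$ at each step. This is the bound $O(s^{-3/2})$. No non-zero multiple of $\nu_r^\pm$ obeys that bound, which gives the remaining claims.
\end{proof}

We can now define the objects in the theorem. Put $a_\pm(n)=|L_\pm(n)|\,n^{-x_\pm}$. A rule $g$ defines the insertion $\nu_g=g\,dP$ in $B_{R+1}$. Let $\Lambda(g)$ and $V(g)$ be the scalars $z$ of its even and its odd part, each multiplied by $(2R+1)^{-2}$ and by the sign of $L_\pm$.

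The explicit rule of Section~\ref{sec:not} gives a positive multiple of $\nu_R^-$. Its rotation and the analogous even rule give the rotation of $\nu_R^-$ and $\nu_R^+$. This proves part (iii) of Theorem~\ref{mainthm}.

\subsection{Many Perturbed Cells}\label{ssec:many}
We identify cells with their centres and write $g_z$ for the rule evaluated in the cell $z$. Expanding the density gives
\begin{equation}\label{eq:expand}
 P^g[\hc{nQ}]=\sum_S\psi(S),\qquad\psi(S)=E\Big[1_{\hc{nQ}}\prod_{z\in S}g_z\Big],
\end{equation}
where $S$ runs through the sets of cells which meet $nD$. In this subsection distances are taken in the maximum norm and rounded up to at least $1$. For $z\in S$, let $d_z$ be the distance from $z$ to the union of $S\setminus\{z\}$ and $\partial(nD)$.

\begin{lem}\label{lem:many}
Let $5/4<\xi<3/2$. Assume that $\|g\|\le Hn^{\xi-2}$ and that $\|T_d\nu_g\|\le Hn^{-2}(n/d)^\xi$ for $R<d\le n$. Then
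$$ \sum_{|S|=k}|\psi(S)|\le\big(Ck^{-1/4}\big)^k,\qquad k\ge1, $$
where $C$ depends only on $Q,R,\xi,H$. For fixed $k$, the contribution of the sets with $\min_zd_z\le\eta n$ tends to zero as $\eta\to0$, uniformly in $n$.
\end{lem}
\begin{proof}
Choose $\beta<5/4$ such that $\chi=\xi-\beta$ satisfies $\beta+3\chi<2$.

Merge the corners of $nD$ into one root vertex, and construct the minimal spanning tree of $S$ and the root by adding edges in order of length. It has $k$ edges. Call a set $U\subset S$ a \emph{group} if it occurs as a component without the root during this construction. Let $m_U$ be the length of the edge which joins it to another component. If $|U|\ge2$, let $l_U$ be the length of the edge which created it.

Fix a small constant $c_0=c_0(Q)$ and a large constant $C_1=C_1(R)$. Around each $z\in S$ take the box of radius $c_0d_z$, or just the cell if this box does not contain it. Around some point of each group $U$ take the annulus with outer radius $c_0m_U$. Its inner radius is $C_1d_z$ if $U=\{z\}$, and $C_1\diam U$ otherwise. Empty annuli are discarded. These boxes and annuli are disjoint, and the outer square of each annulus meets at most one side of $nD$.

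Call an annulus \emph{active} if its configuration allows the inside to influence the crossing. In the bulk this requires four alternating arms. On the scales at which the annulus meets a side, it requires three alternating arms in a half plane. By (F2), an annulus with radii $r$ and $s$ is therefore active with probability at most $C(r/s)^\beta$.

Condition on the configuration outside the boxes. If some annulus is not active, the integral over the boxes vanishes, because each box carries a measure of mass zero. Otherwise it is at most the product of their norms. The annuli are independent, so
$$ |\psi(S)|\le C^k\prod_{z\in S}n^{-2}\Big(\frac n{d_z}\Big)^\xi\Big(\frac{d_z}{m_{\{z\}}}\Big)^\beta\prod_{|U|\ge2}\Big(\frac{\min(\diam U,m_U)}{m_U}\Big)^\beta . $$
We may replace the minimum by $l_U$ at the cost of a factor $C^k$. Indeed, the groups with $l_U\le s<\min(\diam U,m_U)$ are disjoint. Each is spanned by tree edges of length at most $s$, whose total length exceeds $s$. Hence
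$$ \sum_{|U|\ge2}\log\frac{\min(\diam U,m_U)}{l_U}\le\int_0^\infty\sum_{e:\,|e|\le s}\frac{|e|}s\,\frac{ds}s=k . $$
Each tree edge either ends two groups and creates one, or ends one and creates none. So the product telescopes:
\begin{equation}\label{eq:tree}
 |\psi(S)|\le C^kn^{-2k}\prod_{z\in S}(n/d_z)^\chi\prod_e(n/|e|)^\beta .
\end{equation}

It remains to sum this bound. Divide all lengths by $n$. Let $u_z$ be the length of the tree edge from $z$ towards the root, and $b_z$ the distance from $z$ to the boundary. Put $\varrho=k^{-1/2}$ and $w(u)=\max(1,\varrho/u)^\chi$. Then $u^{-\chi}\le\varrho^{-\chi}w(u)$. Each $d_z$ is either $b_z$ or the length of a tree edge at $z$, and an edge serves at most two points.

Moreover $\sum_zu_z^2\le C$. Indeed, the minimal spanning tree also minimises the sum of the squared lengths, and visiting the points along a $\frac12$-H\"older space filling curve gives a bounded sum. Hence $\prod_ze^{-u_z^2/\varrho^2}\ge e^{-Ck}$, and
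$$ |\psi(S)|\le C^k\varrho^{-k\chi}\prod_{z\in S}n^{-2}\,w(b_z)\,w(u_z)^2\,u_z^{-\beta}e^{-u_z^2/\varrho^2}. $$
The average of $w(b_z)$ over a square of side $u\ge1/n$ is at most $Cw(u)$. Since $\beta+3\chi<2$ and $k\le Cn^2$, summing one factor over $z$ gives at most $C\varrho^{2-\beta}$, wherever the parent of $z$ lies.

By Cayley's formula there are at most $C^kk!$ forests on $k$ labelled points rooted at the corners, and each $S$ has $k!$ labellings. Summing from the leaves to the roots gives $(C\varrho^{2-\xi})^k$, and $2-\xi>1/2$. This proves the first claim. For the second, increase $\chi$ slightly in \eqref{eq:tree}. On the sets in question this gains a positive power of $\eta$.
\end{proof}

\subsection{Continuum Limit}\label{ssec:limit}
Let $g_n$ be as in part (i), and put $\omega=(2R+1)^2$. Since $\G_R$ has finite dimension, Lemma~\ref{lem:split} gives
\begin{equation}\label{eq:profile}
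 \|T_d\nu_{g_n}\|\le C\big(|\Lambda(g_n)|a_+(d)+|V(g_n)|a_-(d)+n^{-b}d^{-3/2}\big).
\end{equation}
Choose $\xi$ with $\max(x_-,2-b)<\xi<3/2$. Regular variation gives $a_\pm(d)\le C(n/d)^\xi a_\pm(n)$ for $d\le n$. So Lemma~\ref{lem:many} applies with $H$ independent of $n$.

Fix distinct interior points $z_1,\dots,z_k$ of $D$, and let $S_n$ consist of the cells containing $nz_1,\dots,nz_k$. We claim that $(n^2/\omega)^k\psi(S_n)$ converges. Fix $\eta$ so small that the boxes of radius $2\eta$ around the $z_j$ are disjoint and lie in $D$. Let $\delta<\eta$ and $r=\lfloor\delta n\rfloor$. We compare the two insertions
$$ \nu=\frac{n^2}\omega\,T_r\nu_{g_n}\qquad\text{and}\qquad\tilde\nu=\frac{\la\,\delta^{-x_+}}{c'_+}\,\nu_r^++\frac{v\,\delta^{-x_-}}{c'_-}\,\nu_r^- . $$
We use Lemma~\ref{lem:split} and $b>1/2$ for the first, and \eqref{eq:plate} for the second. For both, the even part has $\ell_r=(\la+o(1))n^{x_+}$, the odd part has $\ell_r=(v+o(1))n^{x_-}$, and the norm is $O(\delta^{-x_-})+o(1)$. By \eqref{eq:norm},
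$$ \limsup_{n\to\infty}\|T_{\eta n}(\nu-\tilde\nu)\|\le C_\eta\,\delta^{y-x_-}=C_\eta\,\delta^{1/8}, $$
and both insertions have bounded norm at scale $\eta n$. Replacing $\nu$ by $\tilde\nu$ at all $k$ points therefore changes $(n^2/\omega)^k\psi(S_n)$ by $O(\delta^{1/8})+o(1)$.

After this replacement we have a fixed linear combination of probabilities of connection events between sides of $nD$ and sides of $k$ square holes of radius $\delta n$. It converges by (F1), to a homogeneous polynomial of degree $k$ in $\la,\RE v,\IM v$. Letting $\delta\to0$ proves the claim. The limit $\psi_k(z_1,\dots,z_k)$ is again such a polynomial, and it does not depend otherwise on $R$ or on the rules.

By \eqref{eq:tree}, the convergence is bounded as long as the points stay away from each other and from $\partial D$. Lemma~\ref{lem:many} controls the remaining sets and the sum over $k$. Hence \eqref{eq:expand} converges to
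$$ F_Q(\la,v)=\sum_{k\ge0}\frac1{k!}\int_{D^k}\psi_k . $$
This proves (i).

By (iii), every $(\la,v)$ is attained by rules which depend linearly on $(\la,v)$. So the $k$-th term is at most $(Ck^{-1/4})^k$ on the unit ball of $\R\times\C$, and the power series converges everywhere. The scaling relation follows by applying (i) at the scales $n$ and $\sigma n$, since $2-x_+=3/4$ and $2-x_-=9/16$.

Finally, let $Q$ be a rectangle crossed from left to right. Applying \eqref{eq:resp} to $\nu$ and letting $\delta\to0$ gives
$$ \psi_1(z)=\la\,\Psi_+(Q-z)+\RE\big(v\,\overline{\Psi_-(Q-z)}\big). $$
By the Schwarz--Christoffel formula, $(\varphi^{-1})'(\zeta)=\rho\prod_j(1-\zeta e^{-i\theta_j})^{-1/2}$. On the unit circle, the fourth power of the tangent vector $i\zeta(\varphi^{-1})'(\zeta)$ is therefore a positive multiple of $e^{4i\bar\theta}$. The sides are parallel to the axes, so $e^{4i\bar\theta}=1$ for every $z$. By continuity, $ie^{i\bar\theta}$ equals its value at the centre, which is $1$. For an upward crossing this value is $i$. This gives the expansion in (ii) and completes the proof of Theorem~\ref{mainthm}. \qed

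\section{Consequences for Random Diode Networks}\label{sec:diode}
Under $P_{p,\ep}$, let the arrows be independent. Those pointing right or up are open with probability $p+\ep$, and the others with probability $p-\ep$. Let $\vartheta(p,\ep)$ be the probability of an infinite directed path from the origin. By \eqref{eq:rel}, this describes the resistor-diode network. For $p=1/2$ it also describes Grimmett's model, in which each edge is oriented right or up with probability $1/2+\ep$, and oppositely otherwise.

Comparison with bond percolation at $p+\ep$ gives the two bounds below with the exponents $1$ and $5/36$. Theorem~\ref{mainthm} improves them to the values which scaling theory predicts when $\phi=4/3$.

\begin{corol}\label{cor:diode}
For every $\gamma>0$ and all small $\ep>0$,
$$ \vartheta(p,\ep)=0\quad\text{if }p\le\tfrac12-\ep^{4/3-\gamma},\qquad\text{and}\qquad\vartheta(\tfrac12,\ep)\le\ep^{5/27-\gamma}. $$
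\end{corol}
\begin{proof}
We have $P_{p,\ep}=P^g$ with $R=0$ and
$$ g=(p-\tfrac12)g_++\ep g_-+O\big((p-\tfrac12)^2+\ep^2\big), $$
where $g_+$ is even and $g_-$ is odd. The effect of $\nu_{g_+}$ on a crossing is a sum of pivotal probabilities. So (F2) and Lemma~\ref{lem:split} give $\Lambda(g_+)\ne0$, and then $a_+(n)\asymp\pi_4(1,n)$ by the formula for $\psi_1$.

Fix a small $\gamma'>0$ and let $N=\ep^{-16/9+\gamma'}$. Suppose that $n\to\infty$ with $n\le N$, and that $(p-\frac12)n^2a_+(n)$ converges. By Theorem~\ref{mainthm}, $P_{p,\ep}[\hc{nQ}]$ then has the same limit as $P_{p,0}[\hc{nQ}]$.

Take first $n=N$ and $p=\frac12-\Gamma/(n^2a_+(n))$. By Kesten's scaling relation \cite{kes,nol}, the probability of $B_n\to\partial B_{2n}$ under $P_{p,0}$ is as small as we wish if $\Gamma$ is large. So the same holds under $P_{p,\ep}$ for small $\ep$. An infinite directed path yields an infinite chain of neighbouring boxes for which the translated event occurs. These events have a finite range of dependence, so a Peierls argument gives $\vartheta(p,\ep)=0$. Here $\frac12-p=\ep^{4/3-3\gamma'/4+o(1)}$. As $\vartheta$ increases with $p$, the first claim follows.

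Now take $p=1/2$. By the one arm exponent \cite{lsw}, for a large fixed $M$ there is $n_0$ such that $P_{1/2,\ep}[B_n\to\partial B_{Mn}]\le M^{-5/48+\gamma'}$ whenever $n_0\le n\le N$. Disjoint annuli are independent, so $\vartheta(\frac12,\ep)\le CN^{-5/48+\gamma'}$. The second claim follows since $\frac{16}9\cdot\frac5{48}=\frac5{27}$.
\end{proof}

We expect that $V(g_-)\ne0$ and that both exponents are sharp. Sharpness of the second one would imply, for small $\ep$, the conjecture discussed in \cite{gri} that $\vartheta(\frac12,\ep)>0$ whenever $\ep\ne0$. We leave these questions open.

\end{document}
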